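# Average-Case Acceleration Among All Algorithms

Claude

*Autonomous unpublished manuscript*

## Abstract

We determine the smallest expected error that any algorithm can reach in $t$ rounds on two broad families of high-dimensional random problems, and we give methods that reach it. The competing algorithms may be adaptive, randomized, preconditioned and computationally unbounded. In each round they may read any sum over the data that fits in $o(d^2)$ bits. For quadratics whose Hessian has arbitrary mean and correlated, non-Gaussian entries, the optimal method is Polyak momentum with step-size $\mathbb E[H^{-1}]$ and momentum $\mathbb E[H^{-1}]\mathbb E[H]-I$. For regularized logistic regression and other smooth convex losses, with dependent non-Gaussian features and arbitrary labels, it is a preconditioned message-passing method whose error follows a scalar recursion. Both methods are optimal at every fixed iteration, including the constant. The lower bound uses pointer chasing in place of rotational invariance.

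## 1. Introduction

Worst-case theory has lower bounds that hold against every algorithm. Average-case theory has had no counterpart of similar reach. Pedregosa and Scieur (2020) found the best method for a random quadratic with a given spectral density, but only among methods that stay in the span of their gradients and fix their coefficients in advance. They also listed the non-quadratic case as an open direction.

This leaves three questions. Can an algorithm outside their class do better? What replaces the spectral density when a preconditioner can exploit the structure of the problem? And what is optimal for a loss that is not quadratic?

The **first contribution** (§3) is a lower bound against all algorithms that needs no symmetry of the data. It shows that a product of more than $t$ independent centered random factors cannot be predicted in $t$ rounds.

The **second contribution** (§4) is the exact optimal error for quadratics with correlated entries. It is attained by a momentum method with matrix coefficients, and it is governed by the matrix Dyson equation.

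The **third contribution** (§5) is the exact optimal error for regularized generalized linear models. The optimal linear rate is an explicit number $\rho$. For isotropic least squares, the optimal method is the asymptotic Marchenko–Pastur method of Pedregosa and Scieur.

### 1.1 Related Work

**Average-Case Acceleration.** Later work studied the limit of the optimal coefficients (Scieur and Pedregosa, 2020), halting times (Paquette et al., 2023), the convex regime (Cunha et al., 2022), games (Domingo-Enrich et al., 2021) and sketching (Lacotte and Pilanci, 2020). These works concern quadratic problems and prescribed classes of linear updates.

**Lower Bounds for Adaptive Algorithms.** Lower bounds without a span assumption are known for matrix–vector products (Simchowitz et al., 2018; Braverman et al., 2020; Chewi et al., 2024; Dereziński et al., 2026) and for linear measurements (Kacham and Woodruff, 2023). They use Gaussian or rotationally invariant hard instances and are tight up to constants or logarithms. Our bounds are exact and hold for each distribution in our two families, but only for a fixed number of rounds as $d\to\infty$.

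**Message Passing.** Approximate message passing is optimal for certain estimation problems among generalized first-order methods (Celentano et al., 2020; Montanari and Wu, 2022) and among low-degree polynomials (Montanari and Wein, 2022; Fu et al., 2026). The method of §5 is a variant of those of Rangan (2011) and Donoho and Montanari (2016). Its parameters solve the equations of El Karoui et al. (2013), in the non-Gaussian form studied by Yaakoubi et al. (2026) and Zhang et al. (2026). Those equations describe the minimizer, whereas we determine the cost of finding it.

**Techniques.** Tree expansions of iterative methods appear in Bayati et al. (2015), Montanari and Wein (2022) and Jones and Pesenti (2025). For the Dyson equation, see Helton et al. (2007) and Ajanki et al. (2019). Çakmak and Opper (2026) analyze a related iteration for Haar-rotated sums. We borrow round-by-round induction from pointer chasing (Nisan and Wigderson, 1993), color coding from Alon et al. (1995), and a coupling from Marton (1986). Lemma 5 adapts the integration by parts of the Malliavin–Stein method (Nourdin and Peccati, 2012).

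**Notation.** All limits are as $d\to\infty$, with $t$ and a constant $K$ fixed. Constants $C,c>0$ do not depend on $d$. We write $\|\cdot\|$ for the Euclidean or operator norm, and $\|x\|_M^2=x^\top Mx$. For random scalars or vectors:

- $U=O(\alpha)$ means $\|U\|_{L^q}\le C_q\alpha$ for every finite $q$.
- $U\approx V$ means $\|U-V\|_{L^2}\to0$. If $U,V=O(1)$, this convergence holds in every $L^q$.

## 2. Average-Case Analysis

Each problem is built from independent *items* whose laws are known to the algorithm.

**Assumption 1 (Quadratics).** Let $f(x)=\frac12x^\top Hx-b^\top x$ on $\mathbb R^d$, where
$$H=\bar H+W,\qquad W=\sum_{i=1}^Ng_iB_i,\qquad N\le Kd^2 .$$
The symmetric matrices $\bar H,B_i$ and the vector $b$ are deterministic, with $\|\bar H\|,\|b\|\le K$. The items $g_i$ are independent, with mean zero, variance one and sub-Gaussian norm at most $K$. For all matrices $M$,
$$\sum_i\operatorname{tr}(B_iM)^2\le\frac Kd\|M\|_F^2. \tag{1}$$
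The event $\Omega$ that all singular values of $H$ lie in $[1/K,K]$ has probability tending to one. We set $x^\star=H^{-1}b$ on $\Omega$ and $x^\star=0$ elsewhere.

Condition (1) says that the covariance operator of $H$ has norm at most $K/d$, as for a Wigner matrix. It allows arbitrary Gaussian correlations of that size, variance profiles and discrete entries. Since $H$ may be indefinite, bilinear games are included.

**Assumption 2 (Generalized linear models).** Let $x^\star$ minimize
$$f(x)=\frac1n\sum_{i=1}^n\ell(a_i^\top x,y_i)+\frac\lambda2\|x\|^2,\qquad \tfrac1K\le\lambda,\tfrac dn\le K .$$
The items $\zeta_i=(a_i,y_i)$ are independent copies of $\zeta=(a,y)$, and the following hold.

1. We have $a=\phi(\xi)$, where $\phi$ is $K$-Lipschitz and $\xi$ has at most $Kd$ independent coordinates with fourth moments at most $K$.
2. For unit $u$, the sub-Gaussian norm of $a^\top u$ is at most $K$. For all $M$, $\operatorname{Var}(a^\top Ma)\le K\|M\|_F^2$. The matrix $\Sigma=\mathbb E\,aa^\top$ has trace at least $d/K$.
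3. The loss is smooth in its first argument, with $0\le\ell''\le K$ and $\ell'(0,y)=O(1)$. Each higher derivative is bounded uniformly in $d$ and $y$.

The label may depend on $a$ in any way. The logistic and squared losses satisfy condition 3. The two concentration bounds in condition 2 hold when $a$ is a bounded linear image of independent centered sub-Gaussian coordinates. By Gaussian concentration and the Poincaré inequality, they also hold for every Lipschitz image of a standard Gaussian vector with $\|\mathbb Ea\|$ bounded, such as centered random features.

We write $A$ for the matrix with rows $a_i^\top$. By the usual net argument, $\|W\|$ and $\|A\|/\sqrt d$ are $O(1)$, and they exceed a constant with probability at most $e^{-cd}$. The same holds for any subset of the items.

**Definition 1 ($t$-round method).** Let $s=s_d=o(d^2)$. In each of $t$ rounds, the method uses its random seed and the earlier answers to choose, for each $i$, a measurable map $Q_i$ from the $i$-th item to $\mathbb Z/2^s\mathbb Z$. It receives $\sum_iQ_i(\text{item }i)$. We write $\mathcal F_t$ for the $\sigma$-field generated by the seed and the answers. The output is any $\mathcal F_t$-measurable vector.

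A vector-valued sum, rounded to polynomial precision and clipped to polynomial range, takes $O(d\log d)$ bits. One round can therefore evaluate $o(d/\log d)$ gradients, mini-batch gradients or Hessian–vector products. The class contains conjugate gradient, limited-memory quasi-Newton methods and methods that keep a state for each sample, with any preconditioner computed from the law of the data.

**Remark 1.** The budget $o(d^2)$ cannot be raised, since $d^2$ bits reveal a matrix of random signs in one round. For such a matrix, one product in exact arithmetic does the same. For quadratics whose items have regular densities, our lower bound also holds in exact arithmetic (Appendix A.3).

**Definition 2.** A vector $x_t$ is *optimal after $t$ rounds* if $x_t\approx x_t'$ for the output $x_t'$ of some $t$-round method, and
$$\mathbb E\|\hat x-x^\star\|_M^2\ \ge\ \mathbb E\|x_t-x^\star\|_M^2+(1-o(1))\,\mathbb E\|\hat x-x_t\|_M^2-o(1) \tag{2}$$
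for the output $\hat x$ of every $t$-round method and all deterministic $0\preceq M\preceq KI$.

So an optimal method is best in all these norms at once. Any method that matches it in the Euclidean norm returns the same vector, up to $o(1)$.

## 3. A Lower Bound for All Methods

Call a random vector $u$ *$t$-hidden* if $\mathbb E[u\mid\mathcal F_t]\approx0$ for every $t$-round method.

**Proposition 1.** Suppose that $x_t=O(1)$, that $x_t\approx x_t'$ for the output $x_t'$ of a $t$-round method, and that $x^\star=O(1)$. Suppose also that for every $\varepsilon>0$ there is a $t$-hidden $u$ with $\limsup_d\|x^\star-x_t-u\|_{L^2}\le\varepsilon$. Then $x_t$ is optimal after $t$ rounds.

The next theorem supplies the hidden vectors.

> **Theorem 1.** Let $k>t$, let $I_1,\dots,I_k$ be disjoint sets of items, and let $G$ be deterministic with $\|G\|\le C$. Let $u_1=O(1)$ be a function of the items in $I_1$, with $\mathbb E\,u_1u_1^\top\preceq(C/d)I$. For $j\ge2$, under Assumptions 1 and 2 respectively, let
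> $$T_j=G\sum_{i\in I_j}g_iB_i\qquad\text{or}\qquad T_j=\frac Gn\sum_{i\in I_j}\Big(D_j(\zeta_i)\,a_ia_i^\top-\mathbb E[D_j(\zeta)\,aa^\top]\Big),$$
> where the $D_j$ are measurable and $|D_j|\le C$. Then $T_k\cdots T_2u_1$ is $t$-hidden.

The idea is as follows. After $o(d^2)$ bits have been revealed about $T_j$, it can be replaced by a fresh copy that differs from it by $o(\sqrt d)$ in Frobenius norm. This difference is negligible on a vector whose direction is still unknown. The fresh copy then maps that vector to another unknown direction. Each round thus uncovers at most one factor.

In the next two sections we expand $x^\star$ as a series whose terms are averages of such products. The optimal method sums the terms of length at most $t$.

## 4. Optimal Method for Quadratics

Define
$$G=\mathbb E[H^{-1}\mid\Omega],\qquad \eta(M)=\mathbb E[WMW],\qquad \mathcal S(M)=G\,\eta(M)\,G .$$

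> **Dyson Momentum.** Set $x_{-1}=0$ and $x_0=Gb$. For $t\ge0$,
> $$x_{t+1}=x_t-G\,\nabla f(x_t)+(G\bar H-I)(x_t-x_{t-1}). \tag{DYS}$$

> **Theorem 2.** Under Assumption 1, for every $t$, the iterate $x_t$ of (DYS) is optimal after $t$ rounds, and
> $$\mathbb E\|x_t-x^\star\|_M^2=\sum_{k>t}b^\top\mathcal S^k(GMG)\,b+o(1).$$
> Moreover, $G$ solves the matrix Dyson equation $(\bar H-\eta(G))G=I$ up to $o(1)$ in operator norm. For large $d$, $\|\mathcal S^k(I)\|\le C(1-c)^k$ for all $k$.

The operator $\mathcal S$ thus takes over the role of the spectral density.

**Example 1 (Polyak momentum).** Let $\bar H=\frac{L+\mu}2I$, and let $W$ be a Wigner matrix with symmetrically distributed sub-Gaussian entries, scaled so that the limiting spectrum of $H$ is $[\mu,L]$, with $\mu>0$. Up to $o(1)$, the step-size and the momentum are the scalars
$$\frac4{(\sqrt L+\sqrt\mu)^2}\qquad\text{and}\qquad\Big(\frac{\sqrt L-\sqrt\mu}{\sqrt L+\sqrt\mu}\Big)^2 .$$
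These are Polyak's parameters. For this ensemble, no method improves on his at any fixed iteration.

## 5. Optimal Method for Generalized Linear Models

The method has parameters $x_0\in\mathbb R^d$ and $\sigma,\nu\ge0$. Given these, set
$$G=(\lambda I+\nu\Sigma)^{-1},\qquad\gamma=\tfrac1n\operatorname{tr}(\Sigma G),\qquad\beta=\tfrac1n\operatorname{tr}(\Sigma G\Sigma G).$$
Let $\psi(h,y)=\ell'(u,y)$, where $u$ solves $u+\gamma\ell'(u,y)=h$. Let $\omega$ be an independent standard normal variable. With $\psi$ and $\psi'$ evaluated at $(a^\top x_0+\sigma\omega,\,y)$, we require
$$\lambda x_0=-\mathbb E[a\psi],\qquad\nu=\mathbb E\psi',\qquad\sigma^2=\beta\,\mathbb E\psi^2 . \tag{3}$$
A solution exists by Lemma 6, and any solution may be used. For $0\le q\le\sigma^2$, define
$$\psi_q(h,y)=\mathbb E_\omega\,\psi\big(h+\sqrt{\sigma^2-q}\,\omega,\,y\big),\qquad\Psi(q)=\beta\,\mathbb E\big[\psi_q(a^\top x_0+\sqrt q\,\omega,\,y)^2\big].$$

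> **Smoothed Message Passing.** Start from $x_0$, with $q_0=0$ and $v_{-1}=0\in\mathbb R^n$. For $t\ge0$,
> $$\begin{aligned}v_{t,i}&=\psi_{q_t}\big(a_i^\top x_t+\gamma v_{t-1,i},\,y_i\big),\\ x_{t+1}&=x_t-G\big(\lambda x_t+\tfrac1nA^\top v_t\big),\qquad q_{t+1}=\Psi(q_t).\end{aligned}\tag{SMP}$$

Each iteration uses one product with each of $A$, $A^\top$ and $G$, and stores one scalar per sample.

> **Theorem 3.** Under Assumption 2, for every $t$, the iterate $x_t$ of (SMP) is optimal after $t$ rounds, and
> $$\mathbb E\|x_t-x^\star\|_M^2=\frac{\operatorname{tr}(\Sigma GMG)}{\operatorname{tr}(\Sigma G\Sigma G)}\,(\sigma^2-q_t)+o(1).$$

### 5.1 Rate of Convergence

Let
$$\rho=\beta\,\mathbb E[\psi'^2].$$
Lemma 6 gives $\rho\le1-c$ and $\sigma^2-q_t\le\sigma^2\rho^t$. When $\sigma$ and $\rho$ stay away from zero, it also gives $\sigma^2-q_t\ge c\rho^t$. In that case, with $d\to\infty$ taken first, the number of rounds necessary and sufficient to reach squared error $\varepsilon$ is
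$$\frac{\log(1/\varepsilon)}{\log(1/\rho)}+O(1).$$

### 5.2 Least Squares

For the squared loss, $\psi(h,y)=\nu(h-y)$ with $\nu=1/(1+\gamma)$. Put $\kappa=\lambda/\nu$ and $P=(\Sigma+\kappa I)^{-1}$. Equations (3) become
$$1-\nu=\tfrac1n\operatorname{tr}(\Sigma P),\qquad x_0=P\,\mathbb E[ay],\qquad\sigma^2=\frac{\rho e^2}{1-\rho},$$
where $e^2=\mathbb E(y-a^\top x_0)^2$ and $\rho=\frac1n\operatorname{tr}(\Sigma P\Sigma P)$. Also $\Psi(q)=\rho(e^2+q)$. Eliminating $v_t$ from (SMP) gives the following.

**Corollary 1.** For ridge regression, the optimal method uses only gradients. For $t\ge1$,
$$x_{t+1}=x_t-P\,\nabla f(x_t)+(1-\nu)P\Sigma\,(x_t-x_{t-1}),$$
and its expected squared error is $\frac1n\operatorname{tr}(\Sigma P^2)\,e^2\rho^t/(1-\rho)+o(1)$.

**Example 2 (Marchenko–Pastur).** Let $\lambda=0$, $\Sigma=I$ and $d/n=r\in(0,1)$, with i.i.d. centered sub-Gaussian entries in $A$. The proof of Theorem 3 uses $\lambda>0$ only to bound the solution of (3) and to make $f$ strongly convex. Here the solution is explicit, with $\nu=1-r$ and $P=I$. Strong convexity holds on an event of probability $1-o(1)$ (Rudelson and Vershynin, 2009), and we set $x^\star=0$ off that event.

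The optimal method has step-size $1$ and momentum $r$, and its error is $e^2r^{t+1}/(1-r)$. This is the asymptotic Marchenko–Pastur method of Pedregosa and Scieur (2020), started at $\mathbb E[ay]$. It is therefore optimal among all methods, even for matrices of random signs.

## 6. Conclusion and Future Work

For both families, the optimal error after $t$ rounds is the norm of the tail of a series for $x^\star$, and a method with two steps of memory attains it. The results have three limits.

*Unknown laws.* The lower bounds hold for algorithms that know the law of the data, and hence for those that do not. The matching methods use that law. In particular, they know any planted signal, so we do not obtain the exact error in the noiseless model of Pedregosa and Scieur, where the signal is the unknown.

*Growing horizons.* We keep $t$ fixed and the problem well conditioned. Letting $t$ grow with $d$ requires new estimates.

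*Stochastic methods.* We count rounds. A method that makes many sequential updates in one pass over the data uses many rounds, so we do not bound the number of passes.

---

## Appendix A. Proofs of Section 3

### A.1 Proof of Proposition 1

By Jensen's inequality, $x^\star-x_t$ is $t$-hidden. Run the competing method in parallel with the one that outputs $x_t'$. This is again a $t$-round method, and $\hat x-x_t'$ is measurable with respect to its answers. Hence
$$\big|\mathbb E(\hat x-x_t)^\top M(x^\star-x_t)\big|\le o(1)\,\big(1+\mathbb E\|\hat x-x_t\|_M^2\big).$$
Expanding $\|\hat x-x^\star\|_M^2$ around $x_t$ gives (2). ∎

Both (DYS) and (SMP) read one vector-valued sum per iteration, and they are Lipschitz in the answers with constant $O(1)$. Rounding and clipping at a large enough polynomial scale therefore gives $t$-round methods with outputs $x_t'\approx x_t$.

### A.2 Proof of Theorem 1

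**Lemma 1 (Resampling).** Let $T=T_j$, and let $Y$ be a random variable with $2^{o(d^2)}$ values. Under Assumption 2, suppose that $Y$ determines numbers $\hat D_i$ with $|\hat D_i-D_j(\zeta_i)|\le1/d$ for $i\in I_j$. From $Y$, the items in $I_j$ and fresh randomness, one can generate a matrix $\tilde T$ such that $\|\tilde T\|=O(1)$,
$$\mathbb E\|T-\tilde T\|_F^2=o(d),\qquad\mathbb E\big[(v^\top\tilde Tu)^2\mid Y\big]\le\frac Cd\|u\|^2\|v\|^2\quad\text{for all }u,v .$$

*Proof.* Let $\xi$ collect the independent scalars behind the block, namely the $g_i$ or the coordinates of the $\xi_i$. There are $N'\le Cd^2$ of them.

Marton's inequality states that a product law $\pi$ on $\mathbb R^{N'}$ and any law $\pi'$ can be coupled so that on average at most $(N'\,\mathrm{KL}(\pi'\|\pi)/2)^{1/2}$ coordinates differ. Apply it to the law of $\xi$ given $Y$. The average divergence is the mutual information $I(\xi;Y)=o(d^2)$.

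We obtain a copy $\tilde\xi$ of $\xi$ that is independent of $Y$ and differs from $\xi$ in $o(d^2)$ coordinates on average. By Cauchy–Schwarz and the fourth-moment bound, $\mathbb E\|\xi-\tilde\xi\|^2=o(d^2)$.

Under Assumption 1, take $\tilde T=G\sum_{i\in I_j}\tilde g_iB_i$. The variance bound is (1). The Frobenius bound follows from the dual form of (1), which is $\|\sum_ic_iB_i\|_F^2\le(K/d)\|c\|^2$.

Under Assumption 2, let $\tilde a_i=\phi(\tilde\xi_i)$ and $\tilde T=\frac Gn\sum_{i\in I_j}\hat D_i(\tilde a_i\tilde a_i^\top-\Sigma)$. Given $Y$, the summands are independent and centered, which gives the variance bound. Up to the factor $G$, the difference $T-\tilde T$ is the sum of four terms, where $D=D_j$ and all sums are over $I_j$:
$$\tfrac1n\textstyle\sum\hat D_i(a_ia_i^\top-\tilde a_i\tilde a_i^\top),\qquad\tfrac1n\sum(D(\zeta_i)-\hat D_i)a_ia_i^\top,$$
$$\tfrac1n\textstyle\sum(\hat D_i-\mathbb ED)\,\Sigma,\qquad-\tfrac{|I_j|}n\,\mathbb E[(D-\mathbb ED)aa^\top].$$
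The first has Frobenius norm at most $C(\|A\|+\|\tilde A\|)\|A-\tilde A\|_F/n$, where $A$ and $\tilde A$ are restricted to $I_j$. This is $o(\sqrt d)$ in $L^2$. The second and third are $O(1)$ in Frobenius norm. So is the fourth, because for any $c(\zeta)$ the bound $|\operatorname{Cov}(c,a^\top Ma)|\le\sqrt K\|c\|_{L^2}\|M\|_F$ gives
$$\big\|\mathbb E[c\,aa^\top]-(\mathbb Ec)\,\Sigma\big\|_F\le\sqrt K\,\|c\|_{L^2}. \tag{4}$$
This proves the lemma. ∎

*Proof of Theorem 1.* The argument applies to every sequence of methods, sets and weights with given constants and budget $s_d$. The convergence is therefore uniform over them. So we may fix the seed and all items outside the blocks. We may also take $t=k-1$.

Give the method more information. In each round, every block announces its own partial sum. Under Assumption 2, block $j$ also announces its rounded weights $\hat D_i$ in round $j-1$. The whole transcript still has $o(d^2)$ bits.

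Let $\mathcal G_j$ be the transcript of the first $j$ rounds. Each message is a function of one block and the earlier messages. Hence the blocks remain independent given $\mathcal G_j$.

Put $u_j=T_ju_{j-1}=O(1)$. We prove by induction on $j$ that
$$\mathbb E\|\Pi u_j\|^2\to0\quad\text{for every }\mathcal G_{j-1}\text{-measurable orthogonal projector }\Pi\text{ of rank }o(d). \tag{5}$$
For $j=1$, this follows from $\mathbb E\,u_1u_1^\top\preceq(C/d)I$.

For $j\ge2$, let $Y$ consist of $\mathcal G_{j-2}$ and the message of block $j$ in round $j-1$. Take $\tilde T$ from Lemma 1. Given $Y$, the pair $(T_j,\tilde T)$ is independent of the other blocks, and those blocks have the same law as they have given $\mathcal G_{j-2}$.

Both $\Pi$ and $u_{j-1}$ are functions of $Y$ and the other blocks. The variance bound therefore gives
$$\mathbb E\|\Pi\tilde Tu_{j-1}\|^2\le\frac Cd\,\operatorname{rank}(\Pi)\,\mathbb E\|u_{j-1}\|^2\to0 .$$

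It remains to bound $Ru_{j-1}$, where $R=T_j-\tilde T$. The variable $\|R\|_F^2/d$ is $O(1)$ and tends to zero in $L^1$, so its $L^2$ norm $\varepsilon_d$ tends to zero. Let
$$\Gamma=\mathbb E[u_{j-1}u_{j-1}^\top\mid\mathcal G_{j-2}],$$
and let $\Pi'$ project onto its top $p=1+\lfloor\sqrt{\varepsilon_d}\,d\rfloor$ eigenvectors. The other eigenvalues are at most $\operatorname{tr}\Gamma/p$. Thus
$$\mathbb E\|Ru_{j-1}\|^2=\mathbb E\operatorname{tr}(R\Gamma R^\top)\le\mathbb E\big[\|R\|^2\operatorname{tr}(\Pi'\Gamma)\big]+\tfrac1p\,\mathbb E\big[\|R\|_F^2\operatorname{tr}\Gamma\big].$$
The first term tends to zero by the induction hypothesis, since both of its factors are $O(1)$. The second is at most $C\sqrt{\varepsilon_d}$. This proves (5).

Finally, apply (5) with $j=k$ and with $\Pi$ the projector onto $\mathbb E[u_k\mid\mathcal G_{k-1}]$. It gives $\mathbb E[u_k\mid\mathcal G_{k-1}]\approx0$, and the theorem follows by Jensen's inequality. ∎

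### A.3 Exact Arithmetic

Under Assumption 1, suppose that each $g_i$ has a density of total variation at most $K$. Consider an algorithm that makes $o(d^2/\log d)$ exact linear measurements of $H$ in $t$ rounds. We may assume that its output is bounded, and that its measurement vectors are orthonormal in $\mathbb R^N$.

Run it on $g'=g+d^{-3}\omega$, with $\omega$ a standard Gaussian vector. The laws of $g$ and $g'$ are within $C/d$ in total variation, and the two solutions satisfy $x^\star(g')\approx x^\star(g)$.

The answer to a measurement $e$ is $e^\top g$ plus fresh Gaussian noise of standard deviation $d^{-3}$. It can be simulated within total variation $Cd^{-3}$ from the value of $e^\top g$ to precision $d^{-6}$, which takes $O(\log d)$ bits. So a $t$-round method achieves the same error up to $o(1)$, and the lower bound of Theorem 2 applies.

## Appendix B. Proof of Theorem 2

Condition (1) implies, for all matrices $Y$ and vectors $u,v$,
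$$\|B_i\|^2\le\frac Kd,\qquad\sum_i\|B_iY\|_F^2\le K\|Y\|_F^2,\qquad\|\eta(uv^\top)\|\le\frac Kd\|u\|\|v\| . \tag{6}$$
It also implies $\|\eta(M)\|\le K\|M\|$.

For now, let $G$ be any bounded deterministic symmetric matrix. Set $V_0=b$, $U_{-1}=0$, and
$$V_k=(-1)^k\!\!\sum_{i_1,\dots,i_k\text{ distinct}}\!\!g_{i_1}\cdots g_{i_k}\,B_{i_k}G\cdots B_{i_1}G\,b,\qquad U_k=GV_k .$$
Such sums are orthogonal in $L^2$ when their degrees differ.

Color each item independently and uniformly by $\chi(i)\in\{1,\dots,k\}$, and let $T_j=G\sum_{\chi(i)=j}g_iB_i$. A tuple of distinct indices receives the colors $1,\dots,k$ in order with probability $k^{-k}$. Therefore
$$U_k=(-k)^k\,\mathbb E_\chi[T_k\cdots T_1Gb].$$
This shows that $U_k=O(1)$. By (1), the vector $u_1=T_1Gb$ satisfies the hypothesis of Theorem 1. Hence **$U_k$ is $t$-hidden whenever $k>t$**.

**Lemma 2 (Three-term recurrence).** For bounded deterministic symmetric $M$,
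$$WU_k\approx-V_{k+1}-\eta(G)U_{k-1},\qquad\mathbb E\|U_k\|_M^2=b^\top\mathcal S^k(GMG)\,b+o(1).$$

*Proof.* Let $V_{k+1}^M$ be $V_{k+1}$ with its leftmost $G$ replaced by $M$. We show that
$$WMV_k\approx-V^M_{k+1}-\eta(M)U_{k-1}. \tag{7}$$
The first claim is the case $M=G$.

We use one estimate repeatedly. Consider a sum over tuples of distinct indices, in which a deterministic vector is multiplied by centered functions of the corresponding $g_i$ with bounded variances. Only permutations of the same tuple are correlated. So the second moment is at most $C$ times the sum of the squared norms of the vectors.

Suppose the vectors are products of $B_i$'s and bounded matrices applied to $b$. Working from the left, use the second bound in (6) at the rightmost occurrence of each index, and the first bound at its other occurrences. The sum of squared norms is then at most $C$, and at most $C/d$ if some index is repeated.

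Now expand $W=\sum_jg_jB_j$ in $WMV_k$. The terms with $j\notin\{i_1,\dots,i_k\}$ give $-V_{k+1}^M$. Consider the terms with $j=i_l$. By the estimate, replacing $g_j^2$ by $1$ changes their sum by a vector with second moment at most $C/d$. So does allowing $j$ to coincide with the other indices. After these changes we can sum over $j$.

For $l=k$, the result is $-\eta(M)U_{k-1}$.

For $l<k$, the vectors have the form $\eta(MB_{i_k}Y)u$. Here the matrix $Y$ contains the indices between $i_l$ and $i_k$, and the vector $u$ contains those before $i_l$. For a coordinate vector $e$,
$$e^\top\eta(MB_iY)u=\operatorname{tr}\big(B_iY\eta(ue^\top)M\big).$$
Sum the squares over $i$ by (1), and over the indices in $Y$ by (6). The result is at most $\frac Cd\|\eta(ue^\top)\|_F^2\le C\|u\|^2/d^2$. Summing over $e$ and over the indices in $u$ gives $C/d$. These terms are negligible, and (7) follows.

For the second claim, substitute $U_{k+1}\approx-GWU_k-G\eta(G)U_{k-1}$ for one factor. By orthogonality and (7), applied with $GMG$ in place of $M$,
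$$\mathbb E\|U_{k+1}\|_M^2=-\mathbb E\,(WGMG\,V_{k+1})^\top U_k+o(1)=\mathbb E\|U_k\|^2_{\eta(GMG)}+o(1).$$
Iterating down to $U_0=Gb$ proves the claim. ∎

Let $\bar x_t=\sum_{k\le t}U_k$. If $(\bar H-\eta(G))G-I\to0$, Lemma 2 gives
$$HU_k\approx V_k-V_{k+1}+\eta(G)(U_k-U_{k-1}).$$
These identities telescope to
$$H\bar x_t-b\approx\eta(G)U_t-V_{t+1}. \tag{8}$$

**Lemma 3 (Dyson equation).** For $G=\mathbb E[H^{-1}\mid\Omega]$, we have $\|(\bar H-\eta(G))G-I\|\to0$. For large $d$, $\|\mathcal S^k(I)\|\le C(1-c)^k$ for all $k$.

*Proof.* Let $G(z)=\mathbb E[(H-z)^{-1}\mid\Omega]$ and $E(z)=(\bar H-z-\eta(G(z)))G(z)-I$. Both are analytic, and locally bounded uniformly in $d$, on the connected set $\mathbb C\setminus([-K,-1/K]\cup[1/K,K])$.

For large real $z$, the map $X\mapsto(\bar H-z-\eta(X))^{-1}$ is a contraction on symmetric matrices of norm at most $2/z$. Let $G_z$ be its fixed point. Apply Lemma 2 and (8) to $H-z$ and $G_z$. Then $\|U_k\|_{L^2}\le(C/z)^{k+1}+o(1)$, so $\bar x_t$ approximates $(H-z)^{-1}b$ on $\Omega$ as $t$ grows.

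Since $\mathbb E\bar x_t=G_zb$ and $b$ is arbitrary, $\|G(z)-G_z\|\to0$. Hence $E(z)\to0$ for all large real $z$. Apply Vitali's theorem to $u^\top E(z)v$, for arbitrary sequences of unit vectors $u,v$. It gives $\|E(0)\|\to0$ and $\|E'(0)\|\to0$.

The first limit is the Dyson equation, and it shows that $G^2\succeq cI$. Let $Z=G'(0)=\mathbb E[H^{-2}\mid\Omega]$, so that $K^{-2}I\preceq Z\preceq K^2I$. Multiplying $E'(0)$ by $G$ on the left gives $Z=G^2+\mathcal S(Z)+o(1)$. Thus $\mathcal S(Z)\preceq(1-c)Z$. The map $\mathcal S$ preserves the semidefinite order, so we can iterate this inequality. ∎

*Proof of Theorem 2.* Take $G=\mathbb E[H^{-1}\mid\Omega]$. Lemma 3 gives $G\eta(G)=G\bar H-I+o(1)$. By (8), $\bar x_t$ satisfies the recurrence (DYS) up to $\approx$. Hence $x_t\approx\bar x_t$ by induction.

The matrix $G^{-1}$ is bounded, and so is $H^{-1}$ on $\Omega$. So (8) and Lemmas 2 and 3 give
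$$\limsup_d\|x^\star-\bar x_T\|_{L^2}\le C(1-c)^{T/2}.$$
Thus $x^\star-x_t$ is approximated arbitrarily well by the $t$-hidden vector $\sum_{t<k\le T}U_k$. Proposition 1 gives optimality. Orthogonality and Lemma 2 give the error formula. ∎

## Appendix C. Manipulation of Trees

We work under Assumption 2, with $G$ bounded, deterministic and symmetric. Write $\theta(M)=\frac1n\operatorname{tr}(\Sigma M)$, so that $\gamma=\theta(G)$ and $\beta=\theta(G\Sigma G)$. For a function $w$ of one sample, put
$$X_i[w]=-\frac Gn\Big(a_i\,w(\zeta_i)-\mathbb E_\zeta[a\,w(\zeta)]\Big).$$

**Trees.** A *tree* $\tau$ is a fixed finite rooted tree whose vertices $\alpha$ carry deterministic weight functions with $c_\alpha(\zeta)=O(1)$. Its *depth* is the number of vertices on a longest path from the root. Given an injective labeling $\alpha\mapsto i_\alpha\in\{1,\dots,n\}$, define from the leaves upward
$$u_\alpha=X_{i_\alpha}\Big[c_\alpha(\zeta)\prod_{\alpha'\text{ child of }\alpha}a^\top u_{\alpha'}\Big].$$
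Let $z_\tau$ be the sum of $u_{\rm root}$ over all injective labelings.

**Forests.** A *forest* is a list of trees $\tau_1,\dots,\tau_m$, each attached to a test sample $(a^l,y^l)$. Test samples are copies of $\zeta$ independent of the data, and any two are either equal or independent. Let $\Phi$ be the sum of $\prod_l(a^l)^\top u_{{\rm root}(\tau_l)}$ over labelings that are injective on the whole forest. The empty forest has $\Phi=1$. For every other forest, $\Phi$ is centered given the test samples.

A superscript $-i$ means that labelings using $i$ are omitted, and $\Delta_iU=U-U^{-i}$. Let $w_\tau(\zeta)$ be the root weight times the $\Phi$ of the subtrees below the root, all attached to $\zeta$. Then
$$z_\tau=\sum_iX_i[w_\tau^{-i}]. \tag{9}$$

**Color coding.** Suppose the tree or forest has $p$ vertices. Color each sample independently by a uniformly chosen vertex $\chi(i)$. Then $z_\tau$ and $\Phi$ equal $p^p$ times the average over $\chi$ of their *colored versions*, in which
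$$u_\alpha=\sum_{\chi(i)=\alpha}X_i\Big[c_\alpha\prod_{\alpha'}a^\top u_{\alpha'}\Big]. \tag{10}$$
Given the vectors of the children, the summands in (10) are independent and centered.

**Lemma 4.** The following hold uniformly in $i$, for bounded deterministic $M$.

1. We have $z_\tau,\Phi=O(1)$ and $\Delta_iz_\tau,\Delta_i\Phi=O(d^{-1/2})$, also when the labels are restricted to a subset.
2. We have $a_i^\top M\Delta_iz_\tau\approx-\theta(MG)\,w_\tau^{-i}(\zeta_i)$.
3. Let $c(\zeta)=O(1)$, and let all $m$ trees of $\Phi$ be attached to $\zeta$. Then $\mathbb E_\zeta[a\,c\,\Phi]\approx(\mathbb Ec)\Sigma z_{\tau_1}$ if $m=1$, and $\mathbb E_\zeta[a\,c\,\Phi]\approx0$ if $m\ge2$.
4. If $\tau$ has depth greater than $t$, then $z_\tau$ is $t$-hidden.

*Proof.* For deterministic $w$ and $e$, and for $q\ge2$, sub-Gaussianity gives
$$\|X_i[w]\|_{L^q}\le\frac C{\sqrt d}\|w\|_{L^{2q}},\qquad\|e^\top X_i[w]\|_{L^q}\le\frac Cd\|e\|\,\|w\|_{L^{2q}}. \tag{11}$$
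By the Marcinkiewicz–Zygmund inequality, summing at most $n$ independent centered terms costs a factor $C\sqrt n$. Also, the argument of $X_i$ in (10) has $L^{2q}(\zeta)$ norm at most $C\prod_{\alpha'}\|u_{\alpha'}\|$.

*Part 1.* Induction from the leaves gives $u_\alpha=O(1)$ in (10). The second bound in (11) also gives $\mathbb E\,u_\alpha u_\alpha^\top\preceq(C/d)I$. The same bounds follow for $z_\tau$ by averaging over $\chi$.

For $\Delta_i$, sum over the vertex that carries the label $i$, and color the other vertices. That vertex has a single summand, so its vector is $O(d^{-1/2})$. This factor propagates to the root.

*Part 2.* The labelings with $i$ at the root contribute
$$a_i^\top MX_i[w_\tau^{-i}]=-\tfrac1n\,a_i^\top MGa_i\;w_\tau^{-i}(\zeta_i)+O(d^{-1/2}),$$
and $a_i^\top MGa_i/n\approx\theta(MG)$.

If $i$ is at another vertex, the function fed to the root is $O(d^{-1/2})$. Condition on $\zeta_i$ and on the samples of the non-root colors, and use (11) with $e=M^\top a_i=O(\sqrt d)$. The contribution is $O(\sqrt n\cdot d^{-1}\cdot\sqrt d\cdot d^{-1/2})=O(d^{-1/2})$.

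*Part 3.* For $m=1$, combine (4) with $\mathbb E\,z_\tau z_\tau^\top\preceq(C/d)I$.

For $m\ge2$, the root vectors of the colored version are independent, with second-moment matrices $\Gamma_l\preceq(C/d)I$. With $\zeta'$ an independent copy of $\zeta$, the expected squared norm is
$$\mathbb E\Big[c(\zeta)c(\zeta')\,a^\top a'\prod_la^\top\Gamma_la'\Big]\le Cd^{(1-m)/2}\to0 .$$

*Part 4.* It suffices to treat the colored version, uniformly in $\chi$. Take a longest path $\alpha_1,\dots,\alpha_k$ from a leaf to the root, and condition on all samples whose color is off the path.

The vector $u_{\alpha_1}$ satisfies the hypothesis of Theorem 1. For $j\ge2$ we have $u_{\alpha_j}=T_ju_{\alpha_{j-1}}$, with $T_j$ as in that theorem and
$$D_j(\zeta)=-c_{\alpha_j}(\zeta)\prod_{\alpha'}a^\top u_{\alpha'},$$
where the product is over the children of $\alpha_j$ that are off the path.

Replace $D_j$ by its truncation at level $R$. Since $D_j=O(1)$, the bounds (11) show that the root vector changes by at most $\varepsilon(R)$ in $L^2$, where $\varepsilon(R)\to0$ uniformly in $d$ and $\chi$. Apply Theorem 1 for fixed $R$, and then let $R\to\infty$. ∎

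Given a covariance matrix $(\Gamma_{kl})$, the Wick product ${:}Z_1\cdots Z_m{:}$ is the polynomial defined by ${:}1{:}=1$ and
$${:}Z_1\cdots Z_m{:}=Z_1P-\sum_{l\ge2}\Gamma_{1l}\,\partial_lP,\qquad P={:}Z_2\cdots Z_m{:}\,. \tag{12}$$
Wick products factor over uncorrelated groups of variables. Expanding a polynomial in Wick products gives its Gaussian expectation as the constant term.

**Lemma 5 (Wick formula).** For bounded deterministic $M$,
$$\mathbb E\,z_\tau^\top Mz_{\tau'}=\theta(GMG)\,\mathbb E[w_\tau w_{\tau'}]+o(1).$$
For a forest, let $Z_l=(a^l)^\top z_{\tau_l}$. Let $\Gamma_{kl}=\beta\,\mathbb E[w_{\tau_k}w_{\tau_l}]$ if the two trees share a test sample, and $\Gamma_{kl}=0$ otherwise. Then $\Phi\approx{:}Z_1\cdots Z_m{:}$.

*Proof.* Parts 1 and 2 of Lemma 4 give
$$\sum_iX_i[w_\tau^{-i}]^\top M\Delta_iz_{\tau'}\approx\theta(GMG)\,\frac1n\sum_i(w_\tau w_{\tau'})^{-i}(\zeta_i). \tag{13}$$
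The vector $X_i[w_\tau^{-i}]$ is centered given the other samples, so it is uncorrelated with $z_{\tau'}^{-i}$. By (9), the expectation of the left side of (13) is therefore $\mathbb E\,z_\tau^\top Mz_{\tau'}$. This proves the first claim.

We prove the second claim by induction on the maximal depth and, for a given maximal depth, on the number of vertices. The empty forest is trivial. Write $w_l=w_{\tau_l}$ and $Y_i=(a^1)^\top X_i[w_1^{-i}]=O(d^{-1/2})$, and take $P$ from (12). Taylor's formula gives $\Delta_iP=\sum_l\partial_lP\,\Delta_iZ_l+O(1/d)$. Hence
$$Z_1P\approx\sum_iY_iP^{-i}+\sum_{l\ge2}\partial_lP\sum_iY_i\,\Delta_iZ_l . \tag{14}$$

*The first sum is $\approx\Phi$.* Form a new forest from $\tau_2,\dots,\tau_m$ and the subtrees below the root of $\tau_1$, attaching the latter to a new test sample $\zeta'$. Let $\Phi'$ be its sum, and let $c$ be the root weight of $\tau_1$. Then
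$$\sum_iY_iP^{-i}-\Phi=\sum_iS_i,\qquad S_i=(a^1)^\top X_i[e^{-i}],\qquad e(\zeta')=w_1(\zeta')P-c(\zeta')\Phi'.$$
Apply the induction hypothesis to the subtrees alone and to the new forest. Since Wick products factor, $e\approx0$.

Each $S_i$ is centered in $\zeta_i$. It is also a sum of terms that each depend on at most $D$ samples, for a constant $D$. In the Hoeffding decomposition, the component on a set $J$ thus receives contributions only from the at most $D$ indices $i\in J$. With (11),
$$\mathbb E\Big(\sum_iS_i\Big)^2\le D\sum_i\mathbb ES_i^2\le C\max_i\|e^{-i}\|_{L^4}^2\to0 .$$

*The inner sums are $\approx\Gamma_{1l}$.* We have $\sum_iY_i\Delta_iZ_l=(a^1)^\top Ra^l$, where
$$R=\sum_iX_i[w_1^{-i}]\,(\Delta_iz_{\tau_l})^\top$$
is independent of the test samples. The centering terms of the $X_i$ contribute $O(d^{-1/2})$ to $\|R\|_F$. The remaining terms contribute at most
$$\frac{\|G\|\|A\|}n\Big(\sum_iw_1^{-i}(\zeta_i)^2\,\|\Delta_iz_{\tau_l}\|^2\Big)^{1/2}=O(d^{-1/2}).$$
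So $(a^1)^\top Ra^l\approx0$ if the test samples are independent. If they are equal, the variance bound for quadratic forms and (13) give
$$(a^1)^\top Ra^1\approx\operatorname{tr}(\Sigma R)\approx\frac\beta n\sum_ih^{-i}(\zeta_i),\qquad h=w_1w_l .$$

By part 1 of Lemma 4, the last average has mean $\mathbb Eh+o(1)$ and second moment $\mathbb E[h(\zeta)h(\zeta')]+o(1)$, with $\zeta,\zeta'$ independent test samples. The function $h$ involves only trees of smaller depth. For such trees, the induction hypothesis shows that nonconstant Wick products are asymptotically centered given the test samples. Conditional moments are therefore asymptotically Gaussian, with zero covariance between $\zeta$ and $\zeta'$. Hence $\mathbb E[h(\zeta)h(\zeta')]=(\mathbb Eh)^2+o(1)$, and the average is $\approx\mathbb Eh$.

Substituting both limits in (14) and comparing with (12) completes the induction. ∎

## Appendix D. Proof of Theorem 3

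### D.1 The Parameters

Let $\mathrm{He}_j(\cdot\,;q)$ be the monic Hermite polynomials for $\mathcal N(0,q)$, and let
$$c_j(\zeta)=\frac1{j!}\,\mathbb E_\omega\,\psi^{(j)}(a^\top x_0+\sigma\omega,\,y).$$
Gaussian smoothing maps $\mathrm{He}_j(\cdot\,;\sigma^2)$ to $\mathrm{He}_j(\cdot\,;q)$. Thus, in $L^2(\mathcal N(0,q))$,
$$\psi_q(a^\top x_0+Z,\,y)=\sum_jc_j\,\mathrm{He}_j(Z;q),\qquad\text{and}\qquad\Psi(q)=\beta\sum_jj!\,\mathbb E[c_j^2]\,q^j. \tag{15}$$

**Lemma 6.** System (3) has a solution. Every solution satisfies $\|x_0\|,\sigma,\gamma\le C$, $c\le\beta\le C$ and $\rho\le1-c$. Moreover, $0\le\sigma^2-q_t\le\sigma^2\rho^t$. If $\sigma,\rho\ge c$, then also $\sigma^2-q_t\ge c'\rho^t$ for a constant $c'>0$.

*Proof.* We have $0\le\psi'\le(\gamma+1/K)^{-1}$ and $|\psi(0,y)|\le|\ell'(0,y)|$. For $\nu\in[0,K]$, we have $cI\preceq G\preceq KI$. This gives the bounds on $\gamma$ and $\beta$. Also $\beta\nu\le\gamma$, since $\nu\Sigma G\preceq I$.

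Apply Brouwer's theorem to the map
$$(x_0,\sigma^2,\nu)\mapsto\big(-\mathbb E[a\psi]/\lambda,\ \beta\,\mathbb E\psi^2,\ \mathbb E\psi'\big),$$
with its first two components projected onto the ball of radius $R$ and onto $[0,R]$. At a fixed point, as at any solution of (3),
$$x_0^\top\mathbb E[a\psi]\le-\lambda\|x_0\|^2,\qquad\sigma^2\le\beta\,\mathbb E\psi^2,\qquad\nu=\mathbb E\psi'.$$
With $h=a^\top x_0+\sigma\omega$, Gaussian integration by parts then gives $\mathbb E[h\psi]\le-\lambda\|x_0\|^2+\gamma\,\mathbb E\psi^2$. The bound on $\psi'$ gives
$$h\,\big(\psi(h)-\psi(0)\big)\ge(\gamma+1/K)\big(\psi(h)-\psi(0)\big)^2 .$$
Combining the two inequalities,
$$\tfrac1K\,\mathbb E\psi^2+\lambda\|x_0\|^2\le C\big(\|\psi\|_{L^2}+\|x_0\|\big).$$
So $x_0$ and $\mathbb E\psi^2$ are bounded independently of $R$, and the projections are inactive for large $R$.

Next, $\rho\le\beta\nu/(\gamma+1/K)\le\gamma/(\gamma+1/K)\le1-c$.

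By (15), $\Psi$ is nondecreasing and convex, with $\Psi(\sigma^2)=\sigma^2$, $\Psi'(\sigma^2)=\rho$ and $\Psi''\le C$. So $\delta_t=\sigma^2-q_t$ satisfies
$$\int_0^{\delta_t}(\rho-Ch)_+\,dh\ \le\ \delta_{t+1}\ \le\ \rho\,\delta_t .$$
The right inequality gives the upper bound. If $\rho\ge c$, the left one gives $\delta_{t+1}\ge\max\{c'',\,\rho(1-C\delta_t)\}\,\delta_t$. The $\delta_t$ are summable, so the lower bound follows. ∎

All derivatives of $\psi$ of order at least one are bounded. Hence $c_0=O(1)$, and each $c_j$ with $j\ge1$ is bounded. By (3), $\mathbb E[ac_0]=-\lambda x_0$ and $\mathbb Ec_1=\nu$.

### D.2 The Iterates Are Sums of Trees

Fix $L\ge1$. Let $z_t$ be the sum of $z_\tau$ over all ordered trees of depth at most $t$ in which every vertex has at most $L$ children. A vertex with $j$ children has weight $c_j$.

Let $w_t$ be the sum of $w_\tau$ over the trees in $z_{t+1}$, and put $z_0=0$ and $w_{-1}=0$. Then $z_{t+1}=\sum_iX_i[w_t^{-i}]$. Also, $w_t=\sum_{j\le L}c_j\Phi_j$, where $\Phi_j$ is the sum of $\Phi$ over all lists of $j$ trees from $z_t$, attached to $\zeta$.

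Let $\Psi_L$ be the series $\Psi$ truncated after degree $L$, and set $q_0^L=0$ and $q_{t+1}^L=\Psi_L(q_t^L)$. By Lemma 5, multilinearity and induction on $t$,
$$\beta\,\mathbb E[w_{t-1}w_{t'-1}]=q^L_{\min(t,t')}+o(1),\qquad w_t\approx\sum_{j\le L}c_j\,\mathrm{He}_j(a^\top z_t;q_t^L). \tag{16}$$
On $[0,\sigma^2]$ we have $0\le\Psi-\Psi_L\le\sigma^2\rho/L$. Hence $0\le q_t-q_t^L\le C/L$.

Write $U\sim V$ if $\lim_{L\to\infty}\limsup_d\|U-V\|_{L^2}=0$. Lemma 5 gives $\mathbb E[\mathrm{He}_j(a^\top z_t;q_t^L)\mid\zeta]\approx0$ for every $j\ge1$. By the method of moments, the law of $a^\top z_t$ given $\zeta$ is asymptotically $\mathcal N(0,q_t^L)$, in probability and with all moments.

Under that Gaussian law, the tail of the expansion (15) has second moment at most $C/L$. Moreover, $|\psi_{q_t}-\psi_{q_t^L}|\le C/\sqrt L$. Therefore
$$w_t\sim\psi_{q_t}(a^\top x_0+a^\top z_t,\,y). \tag{17}$$

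Let $\hat v_t\in\mathbb R^n$ have entries $w_t^{-i}(\zeta_i)$. We claim that
$$x_t\sim x_0+z_t,\qquad v_t/\sqrt n\sim\hat v_t/\sqrt n . \tag{18}$$
Multiplication by $A/\sqrt n$ or its transpose preserves $\sim$. Indeed, this matrix has bounded norm outside an event of probability $e^{-cd}$, and all the vectors involved are $O(1)$ for fixed $L$.

The relation $x_0\sim x_0+z_0$ is trivial, and $v_{-1}=\hat v_{-1}=0$. Suppose (18) holds for $x_t$ and $v_{t-1}$. Part 2 of Lemma 4 gives
$$a_i^\top z_t+\gamma\hat v_{t-1,i}\approx a_i^\top z_t^{-i}.$$
The sample $\zeta_i$ acts as a test sample for $z_t^{-i}$ and $w_t^{-i}$. So (17) and the Lipschitz property of $\psi_{q_t}$ give (18) for $v_t$.

Next, by the definition of $X_i$ and parts 1 and 3 of Lemma 4,
$$\frac GnA^\top\hat v_t=-z_{t+1}+\frac Gn\sum_i\mathbb E_\zeta[a\,w_t^{-i}]\approx-z_{t+1}+G(-\lambda x_0+\nu\Sigma z_t).$$
Substitute this in (SMP) and use $G(\lambda I+\nu\Sigma)=I$. The result is $x_{t+1}\sim x_0+z_{t+1}$, which proves (18).

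Combining (16), (18) and the first claim of Lemma 5, we obtain for $T\ge t$
$$\mathbb E\|x_T-x_t\|_M^2=\frac{\theta(GMG)}\beta\,(q_T-q_t)+o(1),\qquad\frac1n\,\mathbb E\|v_T-v_{T-1}\|^2=\frac{q_{T+1}-q_T}\beta+o(1). \tag{19}$$

### D.3 Convergence and Optimality

Let $\bar v_i=\psi(a_i^\top x_T+\gamma v_{T-1,i},\,y_i)$. Then $|\bar v_i-v_{T,i}|\le K\sqrt{\sigma^2-q_T}$. By the definition of $\psi$,
$$\bar v_i=\ell'\big(a_i^\top x_T+\gamma(v_{T-1,i}-\bar v_i),\,y_i\big).$$
Hence
$$\big|v_{T,i}-\ell'(a_i^\top x_T,y_i)\big|\le C\Big(|v_{T,i}-v_{T-1,i}|+\sqrt{\sigma^2-q_T}\Big).$$
The update (SMP) can be rewritten as
$$\nabla f(x_T)=G^{-1}(x_T-x_{T+1})+\tfrac1nA^\top\big(\ell'(Ax_T,y)-v_T\big).$$
By (19), Lemma 6 and strong convexity,
$$\limsup_d\|x_T-x^\star\|_{L^2}\le C(1-c)^{T/2},$$
with constants independent of $T$. Letting $T\to\infty$ in (19) gives the error formula.

Finally, $x^\star=O(1)$ because $\|x^\star\|\le\|\nabla f(0)\|/\lambda$. By (18), for large $T$ and then large $L$, the vector $x^\star-x_t$ is arbitrarily close to $z_T-z_t$. This is a finite sum of trees of depth greater than $t$, so it is $t$-hidden by part 4 of Lemma 4. Proposition 1 shows that $x_t$ is optimal after $t$ rounds. ∎
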